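\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prg}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\nov}{[\![q]\!]}

\title{The second Betti number of a monotone GKM manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed monotone symplectic manifold of dimension $2n$, with a Hamiltonian torus action of GKM type. We prove that $b_2(X)\leq 2n$, and that equality holds exactly when the GKM graph of $X$ is that of a product of del Pezzo surfaces of degree $6$. This gives the largest value of $b_2$ in every dimension, and extends Casagrande's bound for toric Fano manifolds. No integrable complex structure is assumed, and the rank of the torus is arbitrary. The proof rests on an analysis of the poles of the eigenvalues of equivariant quantum multiplication.
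\end{abstract}

\maketitle

\section{Introduction}

\noindent The Picard number of a complex Fano manifold is bounded in each dimension \cite{KMM}, but the optimal bound is known only up to dimension $4$ \cite{Cas24}. The symplectic counterparts of Fano manifolds are the closed monotone manifolds, those for which $c_1$ is a positive multiple of $[\omega]$. Mori theory is not available for them, and a basic problem is to bound their topology in the presence of a Hamiltonian torus action, see \cite{GHS,CPS,CK,Hol}. In this paper we solve this problem for the second Betti number and for actions of GKM type.

Recall that an action is GKM if it has finitely many fixed points, and the weights at each of them are pairwise linearly independent. The fixed points and the invariant spheres are then the vertices and the edges of a graph. The manifold is \emph{positive} if $c_1$ is positive on every edge; every monotone GKM manifold is positive.

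\begin{thm}\label{main}
Let $X$ be a positive Hamiltonian GKM manifold of dimension $2n$. Then $b_2(X)\leq 2n$ if $n$ is even, and $b_2(X)\leq 2n-1$ if $n$ is odd.
\end{thm}

Both bounds are sharp: if $S$ is the blow-up of $\pr^2$ at three non-collinear points, they are attained by the toric manifolds $S^{n/2}$ and $\pr^1\times S^{(n-1)/2}$. When $b_2(X)=2n$ we also determine the graph, see Th.~\ref{main2}. The case of arbitrary actions with isolated fixed points is not settled here.

We call $c_1\cdot\beta$ the \emph{degree} of a class $\beta\in H_2(X,\Z)$, and we call an edge of degree one a \emph{line}. The inequality $b_2(X)\leq 2n$ comes from the following statement.

\begin{thm}\label{special}
Let $X$ be as in Th.~\ref{main}, and $\rho=b_2(X)$. There are a fixed point $p$ and a basis $\beta_1,\dotsc,\beta_\rho$ of $H_2(X,\Q)$, consisting of sums of classes of edges, such that
$$\sum_{i=1}^{\rho}(\deg\beta_i-1)\leq n,$$
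and every $\beta_i$ of degree one is the class of a line through $p$.
\end{thm}

\begin{corollary}\label{cor}
If every fixed point lies on at most $\ell$ lines, then $b_2(X)\leq n+\ell$. If every edge has degree at least $\iota$, then $b_2(X)(\iota-1)\leq n$.
\end{corollary}

\medskip

\noindent{\bf Previous work.}

\smallskip

\noindent{\sc Toric varieties.} Batyrev conjectured that a toric Fano $n$-fold has Picard number at most $2n$. This was proved, together with the equality case, by Casagrande \cite{Cas06}. It has been extended to spherical varieties by Gagliardi and Hofscheier \cite{GH}, and to Gorenstein toric varieties by He and Nill \cite{HN}. In the toric case the fixed point of Th.~\ref{special} corresponds to a special facet in the sense of \O bro \cite{Obr}, and our final count is the one of \cite{Cas06}. The toric construction of that facet uses the invariant divisors, which a GKM manifold need not have.

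\smallskip

\noindent{\sc Hamiltonian actions.} Godinho, von Heymann and Sabatini \cite{GHS} obtained constraints on Betti numbers from the Chern number $c_1c_{n-1}$. Charton and Kessler \cite{CK} showed that monotone GKM $6$-manifolds are diffeomorphic to Fano $3$-folds. The second inequality of Cor.~\ref{cor} is the symplectic form of the generalized Mukai inequality \cite{CPS}. Holmes \cite{Hol} proved it, by means of Gromov--Witten theory, for GKM manifolds of large pseudoindex or having a suitable vertex. That inequality is empty as soon as there is a line, which is the case that matters for Th.~\ref{main}.

\smallskip

\noindent{\sc Quantum cohomology.} The generalized Mukai conjecture for complex Fano manifolds is proved in \cite{OAI}. From that paper we take the idea of extracting linearly independent curve classes from algebraically independent eigenvalues of quantum multiplication. There the independence is deduced from the positivity of counts of free rational curves, which we do not have in the symplectic setting.

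\medskip

\noindent{\bf Strategy of the proof.} Each fixed point $p$ determines a character $\chi_p$ of equivariant quantum cohomology. Its values are power series whose coefficients are rational functions of the equivariant parameters. On classes of cohomological degree two, $\chi_p$ is the gradient of a series $u_p$, Givental's canonical coordinate \cite{Giv98}.

The key step is to show that $\chi_p$ has a pole along the weight of every edge at $p$. This forces the characters at the two ends of the edge to be conjugate. Since the graph is connected, we deduce that the Hessian determinant of $u_p$ is not zero.

Then we choose $p$ where this determinant has the lowest order. Its leading coefficients have at most simple poles along the $n$ weights at $p$, and no other poles. Comparing degrees gives Th.~\ref{special}.

\medskip

\noindent{\bf Summary.} Section \ref{prel} fixes the notation and states what we use from Gromov--Witten theory. Section \ref{char} studies the characters $\chi_p$ and their poles. Th.~\ref{special} is proved in Section \ref{hess}. Section \ref{eq} treats the case $b_2=2n$ and completes the proof of Th.~\ref{main}.

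\section{Notation and preliminaries}\label{prel}

\noindent Throughout the paper $X$ is a closed connected symplectic manifold of dimension $2n>0$, with a Hamiltonian action of a compact torus $T$ which is GKM and positive. We set $\rho:=b_2(X)$ and $\Lambda:=H_2(X,\Z)\cong\Z^\rho$.

The graph $\Gamma$ of $X$ is connected and $n$-valent, and has no multiple edges. If $e$ is an edge from $p$ to $p'$, we denote by $w_e$ its weight at $p$; its weight at $p'$ is $-w_e$. A generic vector in the Lie algebra of $T$ is positive on all the weights at exactly one vertex, because a component of the moment map has a unique local extremum of each kind.

Let $R:=H^*_T(pt,\Q)$, with fraction field $K$, and let $\cH:=H^*_T(X,\Q)$. We grade both by half the cohomological degree. The $R$-module $\cH$ is free, with generators in degrees between $0$ and $n$, and the pairing $(a,b)=\int_Xab$ is perfect. By \cite{GKM}, restriction to the fixed points gives
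\begin{equation}\label{gkm}
\cH=\Bigl\{(a|_p)\in\bigoplus_pR\ \Big|\ a|_p-a|_{p'}\in(w_e)\text{ for every edge $e$ from $p$ to $p'$}\Bigr\}.
\end{equation}
The letter $D$ always denotes an element of $H^2_T(X,\Q)$. For an edge $e$ from $p$ to $p'$ we have
\begin{equation}\label{abbv}
D|_p-D|_{p'}=(D\cdot e)\,w_e.
\end{equation}
The equivariant first Chern class restricts at $p$ to the sum of the weights. We denote by $\eu_p$ the product of the weights at $p$, and by $[p]\in\cH$ the class of $p$, so that $[p]|_p=\eu_p$.

For an irreducible polynomial $\alpha\in R$, let $\cO_\alpha\subset K$ be the localization of $R$ at $(\alpha)$. Its elements are said to be \emph{regular along $\alpha$}.

If $B$ is a ring, $B\nov$ is the ring of series $\sum b_\beta q^\beta$, where $\beta\in\Lambda$ and $\deg\beta\geq0$, with finitely many terms in each degree. We write $f^{(d)}$ for the sum of the terms of $f$ with $\deg\beta=d$, and $\ord f$ for the least $d$ with $f^{(d)}\neq0$. Note that $B\nov$ is a power series ring in one variable over a ring of Laurent polynomials. Hence it is a normal domain whenever $B$ is a noetherian normal domain. We define derivations $\partial_D$ by $\partial_Dq^\beta=(D\cdot\beta)q^\beta$.

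Let $e$ be an edge starting at $p$, and split its normal bundle into equivariant line bundles with degrees $m_j$ and weights $w_j$ at $p$. The Euler class of the virtual representation $H^0-H^1$ of this bundle is
$$\nu_e:=\prod_{m_j\geq0}\ \prod_{i=0}^{m_j}(w_j-iw_e)\cdot\prod_{m_j<0}\ \prod_{i=1}^{-m_j-1}(w_j+iw_e)^{-1}.$$
It is a unit of $\cO_{w_e}$. By the fixed point formula for characters, it depends only on the weights at the two ends of $e$.

Equivariant Gromov--Witten invariants with descendants are constructed for Hamiltonian actions by Hirschi \cite{Hir}, who proves the usual axioms and the localization formula for GKM manifolds; see also \cite{Hol}, and \cite{LS} for the projective case. We need only genus zero. Parts $(a)$ and $(b)$ below are standard consequences of the axioms, see \cite[\S6]{Giv96}.

\begin{thm}[\cite{Hir}]\label{gw}
The invariants $\langle a_1\psi^{k_1},\dotsc,a_m\psi^{k_m}\rangle_\beta$, for $a_i\in\cH$, are $R$-multilinear, take values in $R$, and have the following properties.
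\begin{enumerate}[$(a)$]
\item They define on $\cH\otimes_RR\nov$ a graded, commutative and associative product $*$ with unit, which deforms the cup product. We have
$$D*a=Da+\sum_{\beta\neq0}(D\cdot\beta)\,q^\beta A_\beta a,\qquad\text{where }(A_\beta a,b)=\langle a,b\rangle_\beta.$$
\item For a fixed point $p$ set
$$J_p(a):=a|_p+\sum_{\beta\neq0}q^\beta\Bigl\langle a,\frac{[p]}{z-\psi}\Bigr\rangle_\beta,$$
expanded in powers of $1/z$ and extended $R\nov$-linearly in $a$. Then for every $a\in\cH$ we have $(z\partial_D+D|_p)J_p(a)=J_p(D*a)$.
\item Each invariant is a sum over trees. The vertices $v$ of a tree are labelled by fixed points $p_v$, and the marked points are distributed among them. Each edge of the tree is labelled by an edge $e$ of $\Gamma$ joining the corresponding fixed points and by an integer $k\geq1$, so that $\sum k[e]=\beta$. The contribution of the tree is
$$\frac1{|\operatorname{Aut}|}\prod_{\text{edges}}E(e,k)\prod_v\biggl(\eu_{p_v}^{\operatorname{val}(v)-1}\int_{\overline M_{0,N_v}}\frac{\prod_{i\in v}a_i|_{p_v}\psi_i^{k_i}}{\prod_{\text{edges at }v}(w_e/k-\psi)}\biggr).$$
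Here $N_v$ counts the edges and the marked points at $v$, the factor $E(e,k)\in K$ depends only on $e$ and $k$, and $E(e,1)=-1/(w_e^2\nu_e)$.
\end{enumerate}
\end{thm}

The integrals in $(c)$ are computed, and in the unstable cases defined, by
\begin{equation}\label{vertex}
\int_{\overline M_{0,N}}\prod_{i=1}^m\frac1{\omega_i-\psi_i}=\Bigl(\prod_{i=1}^m\frac1{\omega_i}\Bigr)\Bigl(\sum_{i=1}^m\frac1{\omega_i}\Bigr)^{N-3}.
\end{equation}

Only sums of classes of edges occur in the theorem, and by positivity there are finitely many such sums in each degree. The operator $A_\beta$ has degree $1-\deg\beta$, so it vanishes for $\deg\beta>n+1$. Therefore the sum in $(a)$ is finite.

\section{The characters of quantum cohomology}\label{char}

\noindent In this section we attach a character to each fixed point and locate its poles. The main result is Prop.~\ref{pole}.

\begin{lemma}\label{blocks}
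For every fixed point $p$ there is a unique homomorphism of $K\nov$-algebras $\chi_p\colon(\cH\otimes_RK\nov,*)\to K\nov$ which in order zero is the restriction to $p$. The $\chi_p$'s are a basis of the dual module. Moreover:
\begin{enumerate}[$(a)$]
\item for $a\in\cH$ homogeneous, the coefficient of $q^\beta$ in $\chi_p(a)$ is homogeneous of degree $\deg a-\deg\beta$;
\item if $\alpha$ is irreducible and does not divide $\eu_p$, then $\chi_p(\cH)\subset\cO_\alpha\nov$;
\item let $e$ be an edge from $p$ to $p'$ with weight $\alpha$, and set $A:=\cO_\alpha\nov$. There is an idempotent $\varepsilon\in\cH\otimes_RA$ on which $\chi_p$ and $\chi_{p'}$ equal $1$ and the other characters vanish. The $A$-module $\varepsilon*(\cH\otimes_RA)$ has a basis $\varepsilon,x$ such that $\xi:=\chi_p(x)$ and $\xi':=\chi_{p'}(x)$ satisfy
$$\xi^{(0)}=\alpha,\qquad\xi'^{(0)}=0,\qquad s:=\xi+\xi'\in A,\qquad m:=\xi\xi'\in A.$$
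\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{gkm}, $\cH\otimes_RK$ is a product of copies of $K$, one for each fixed point. The edges with weight proportional to a given $\alpha$ are pairwise disjoint. Thus $\cH\otimes_R\cO_\alpha$ has a factor $\cO_\alpha[x]/(x(x-\alpha))$ for each such edge, and a factor $\cO_\alpha$ for each remaining fixed point.

Our rings are complete with respect to the order. Hence the idempotents lift uniquely, and a basis of a factor lifts to a basis of the lifted factor. This gives the characters, $(b)$, and $(c)$; note that $\xi$ and $\xi'$ are the two roots of the monic quadratic equation of $x$ over $A$. Finally $(a)$ follows from uniqueness, since $*$ is graded.
\end{proof}

In the setting of $(c)$, for every $a\in\cH$ we can write $\varepsilon*a=g\varepsilon+g'x$, and then
\begin{equation}\label{gg}
\chi_p(a)=g+g'\xi,\qquad\chi_{p'}(a)=g+g'\xi',\qquad g,g'\in A.
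\end{equation}
For $a=D$ we have $g'^{(0)}=D\cdot e$ by \eqref{abbv}.

The next lemma is due to Givental \cite{Giv98}. We include the argument, since we need the first terms explicitly.

\begin{lemma}\label{givental}
There is a series $u_p=\sum u_{p,\beta}q^\beta\in K\nov$, supported on non-zero sums of classes of edges, such that
$$F(a):=e^{-u_p/z}J_p(a)=a|_p+\sum_{e\ni p}\sum_{k\geq1}\frac{C_{e,k}(a)}{z+w_e/k},$$
where $C_{e,k}(a)\in K\nov$ has order at least $k\deg e$. If $e$ goes from $p$ to $p'$ and has degree $d$, then
\begin{equation}\label{residue}
C_{e,1}([p'])^{(d)}=-\frac{\eu_p\eu_{p'}}{w_e^2\nu_e}\,q^{[e]}.
\end{equation}
Moreover
\begin{equation}\label{uone}
u_p^{(1)}=\sum_{\text{lines }e\ni p}\frac{\eu_p}{w_e^2\nu_e}\,q^{[e]}.
\end{equation}
\end{lemma}

\begin{proof}
Root each tree contributing to $J_p(a)$ at the vertex carrying the second marked point; this vertex is labelled by $p$. Set $y:=1/z$, and attach to a branch starting with $(e,k)$ the element $t:=k/w_e$ of $K$.

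Suppose that the root has $r$ branches. By \eqref{vertex} its integral is
$$y\,t_1\cdots t_r\,(y+t_1+\cdots+t_r)^{r-1}$$
if it carries the first marked point too, and the same expression with exponent $r-2$ otherwise. Apart from the factor $a|_p$ in the first case, the rest of the contribution is multiplicative over the branches.

Let $c_t\in K\nov$ be the total contribution of the unmarked branches with a given $t$, each counted with its factor $t\eu_p$. Let $c_t(a)$ be the same sum for the branches containing the first marked point. Then
$$J_p(a)=a|_p\,G(y)+\sum_tc_t(a)\,\frac y{y+t}\,G(y+t),$$
where
$$G(y):=\sum_{r\geq0}\frac1{r!}\sum_{t_1,\dotsc,t_r}y\,(y+t_1+\cdots+t_r)^{r-1}c_{t_1}\cdots c_{t_r}.$$
Define $u_p$ as the solution of positive order of $u=\sum_tc_te^{tu}$. Lagrange inversion gives $G(y)=e^{yu_p}$, so that
$$F(a)=a|_p+\sum_t\frac{c_t(a)\,e^{tu_p}}{1+tz}.$$
A branch starting with $(e,k)$ has degree at least $k\deg e$, and equality holds only if it has a single edge. This gives the bound on the order. Evaluating the branches with one edge and $k=1$ gives \eqref{residue} and \eqref{uone}.
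\end{proof}

By Th.~\ref{gw}$(b)$, for every $a\in\cH$ we have
\begin{equation}\label{qde}
(z\partial_D+D|_p+\partial_Du_p)F(a)=F(D*a).
\end{equation}
The coefficients of $F$ have no pole at $z=0$. So we can set $F^0:=F|_{z=0}$ and write $F^0=\sum_rf_r\chi_r$, where $r$ ranges over the fixed points and $f_r\in K\nov$.

\begin{corollary}\label{gradient}
We have $\chi_p(D)=D|_p+\partial_Du_p$. Moreover $f_{p'}=0$ for every $p'$ adjacent to $p$.
\end{corollary}

\begin{proof}
At $z=0$, equation \eqref{qde} gives $f_r\,(\chi_r(D)-D|_p-\partial_Du_p)=0$ for all $r$ and $D$. The first claim follows because $f_p^{(0)}=1$. For the second one take $D=c_1$, whose restrictions to $p$ and $p'$ differ by \eqref{abbv}.
\end{proof}

\begin{proposition}\label{pole}
In the setting of Lemma \ref{blocks}$(c)$, $\xi$ does not belong to the fraction field of $A$.
\end{proposition}

\begin{proof}
Suppose that it does. Since $\xi$ is integral over the normal domain $A$, we have $\xi\in A$. Then $\chi_p(\cH)\subset A$ by \eqref{gg}, and $u_p\in A$ by Cor.~\ref{gradient}.

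Set $d:=\deg e$, and let $B$ be the localization of $R[z]$ at the prime ideal $(\alpha,z)$. We denote by $F_\beta$ and $F^0_\beta$ the coefficients of $q^\beta$ in $F$ and $F^0$.

\smallskip

We first show that
\begin{equation}\label{low}
F_\beta(a)\in B\quad\text{for every $a\in\cH$ and every $\beta$ with }\deg\beta<d.
\end{equation}
By Lemma \ref{givental}, the coefficient of $q^\beta$ in $J_p(a)$ becomes a polynomial in $z$ after multiplication by a power of $z$ and by factors $z+w_{e'}/k$ with $e'\neq e$. This polynomial lies in $R[z]$, because the Gromov--Witten invariants lie in $R$. By the GKM condition the factors $z+w_{e'}/k$ are units of $B$, so the coefficient lies in $B[1/z]$.

Since $u_p\in A$, also $F_\beta(a)$ lies in $B[1/z]$. It has no pole along $z=0$, and \eqref{low} follows.

\smallskip

Next we show that
\begin{equation}\label{atzero}
F^0_{[e]}([p'])\in\cO_\alpha.
\end{equation}
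By Cor.~\ref{gradient} we have $F^0(\varepsilon)=f_p$ and $F^0(\varepsilon*[p'])=f_p\,\chi_p([p'])$. The first equality and \eqref{low} show that the coefficients of $f_p$ in order less than $d$ are regular along $\alpha$. The series $\chi_p([p'])$ lies in $A$ and has positive order. Hence the coefficient of $q^{[e]}$ in $F^0(\varepsilon*[p'])$ is regular along $\alpha$.

On the other hand $\varepsilon*[p']-[p']$ lies in $\cH\otimes_RA$ and has positive order. By \eqref{low} its contribution to that coefficient is regular too, and we get \eqref{atzero}.

\smallskip

Now take $D=c_1$ and $a=[p']$ in \eqref{qde}, and compare the coefficients of $q^{[e]}$. Since $D|_p-D|_{p'}=d\alpha$, we find that
$$P:=d\,(z+\alpha)\,F_{[e]}([p'])$$
is an $\cO_\alpha$-linear combination of terms $F_\beta(b)$ with $b\in\cH$ and $\deg\beta<d$. Thus $P\in B$ by \eqref{low}.

By \eqref{atzero}, $P|_{z=0}$ is divisible by $\alpha$, so $P$ lies in the maximal ideal of $B$. But \eqref{residue} gives
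$$P|_{z=-\alpha}=-d\,\frac{\eu_p\eu_{p'}}{\alpha^2\nu_e},$$
which is a unit of $\cO_\alpha$. This is a contradiction.
\end{proof}

\begin{corollary}\label{linear}
If $\chi_p(D)=0$ for some fixed point $p$, then $D=0$.
\end{corollary}

\begin{proof}
Let $p'$ be adjacent to $p$, and write $\chi_p(D)=g+g'\xi$ as in \eqref{gg}. By Prop.~\ref{pole} we get $g=g'=0$, so that $\chi_{p'}(D)=0$. Since $\Gamma$ is connected, all the characters vanish on $D$, and therefore $D=0$.
\end{proof}

\section{Special fixed points}\label{hess}

\noindent In this section we prove Th.~\ref{special}. Choose classes $D_1,\dotsc,D_\rho$ lifting a basis of $H^2(X,\Z)$, let $q_1,\dotsc,q_\rho$ be the monomials given by the dual basis, and write $\partial_i$ for $\partial_{D_i}$. We set
$$h_p:=\det\bigl(\partial_i\partial_ju_p\bigr)=\det\bigl(\partial_i\chi_p(D_j)\bigr)\in K\nov.$$
Using another basis of $H^2(X,\Q)$ multiplies $h_p$ by a non-zero rational number. By Lemma \ref{blocks}$(a)$, the coefficient of $q^\beta$ in $h_p$ is homogeneous of degree $\rho-\deg\beta$.

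We will use the following classical fact.

\begin{lemma}[\cite{Ros}, Prop.~4]\label{ros}
Let $E\subset L$ be fields of characteristic zero. Let $v_1,\dotsc,v_r\in L^*$, and let $c_1,\dotsc,c_r\in E$ be linearly independent over $\Q$. If $\sum c_l\,dv_l/v_l=0$ in $\Omega_{L/E}$, then $dv_l=0$ for every $l$.
\end{lemma}

\begin{proposition}\label{nonzero}
We have $h_p\neq0$ for every fixed point $p$.
\end{proposition}

\begin{proof}
The series $y_j:=\chi_p(D_j)$ are eigenvalues of matrices whose entries are Laurent polynomials in the $q_i$'s. Hence $L:=K(q_1,\dotsc,q_\rho,y_1,\dotsc,y_\rho)$ is algebraic over $K(q_1,\dotsc,q_\rho)$, and the forms $\eta_i:=dq_i/q_i$ are a basis of $\Omega_{L/K}$. We have $dy_j=\sum_i(\partial_i\partial_ju_p)\eta_i$, so that
\begin{equation}\label{lagr}
\sum_jdy_j\wedge\eta_j=0.
\end{equation}

Assume that $h_p=0$. Then $E:=K(y_1,\dotsc,y_\rho)$ has a transcendence basis $t_1,\dotsc,t_r$ over $K$ with $r<\rho$. Write $dy_j=\sum_ka_{jk}\,dt_k$ with $a_{jk}\in E$, and set
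$$W:=\Bigl\{(b_j)\in E^\rho\ \Big|\ \sum_jb_j\eta_j=0\text{ in }\Omega_{L/E}\Bigr\}.$$
By \eqref{lagr} and Cartan's lemma, each $\sum_ja_{jk}\eta_j$ is a combination of $dt_1,\dotsc,dt_r$. Thus the columns of $(a_{jk})$ lie in $W$. Moreover $W\neq E^\rho$, because the $\eta_j$'s span the non-zero space $\Omega_{L/E}$.

The space $W$ is spanned by integral vectors. Indeed given $(b_j)\in W$, write $b_j=\sum_lm_{jl}c_l$ with $m_{jl}\in\Z$ and the $c_l$'s linearly independent over $\Q$. Applying Lemma \ref{ros} to $v_l=\prod_jq_j^{m_{jl}}$ shows that each $(m_{jl})_j$ lies in $W$.

Therefore some non-zero rational vector $(n_j)$ is orthogonal to $W$, and $\sum n_j\,dy_j=0$. For $D:=\sum n_jD_j$ this means that $\chi_p(D)=D|_p$. By Cor.~\ref{linear} we get $D=D|_p$ in $\cH$, which is impossible because $D$ has non-zero image in $H^2(X,\Q)$.
\end{proof}

\begin{lemma}\label{trace}
In the setting of Lemma \ref{blocks}$(c)$, both $h_p+h_{p'}$ and $\xi h_p+\xi'h_{p'}$ belong to $A$.
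\end{lemma}

\begin{proof}
Write $\chi_p(D_j)=g_j+g_j'\xi$ as in \eqref{gg}. Differentiating $\xi^2-s\xi+m=0$ we obtain
$$\partial_i\chi_p(D_j)=\bigl(\partial_ig_j+\xi\,\partial_ig_j'\bigr)+g_j'\,\frac{\xi\,\partial_is-\partial_im}{2\xi-s}.$$
The second summand is a matrix of rank at most one, so the denominator $2\xi-s=\xi-\xi'$ occurs at most once in the determinant.

The same formulas hold at $p'$, with $\xi'$ in place of $\xi$. Hence there are $b,b'\in A$ such that
$$(\xi-\xi')\,h_p=b+b'\xi,\qquad(\xi'-\xi)\,h_{p'}=b+b'\xi'.$$
It follows that $h_p+h_{p'}=b'$ and $\xi h_p+\xi'h_{p'}=b+b's$.
\end{proof}

\begin{definition}
A fixed point $p$ is {\bf special} if $\ord h_p\leq\ord h_r$ for every fixed point $r$.
\end{definition}

\begin{proposition}\label{order}
Let $p$ be special and $d:=\ord h_p$. Then the coefficients of $\eu_ph_p^{(d)}$ are homogeneous polynomials of degree $n+\rho-d$. In particular $d\leq n+\rho$.
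\end{proposition}

\begin{proof}
The order $d$ is finite by Prop.~\ref{nonzero}. By Lemma \ref{blocks}$(b)$, the coefficients of $h_p$ can have poles only along the weights at $p$.

Let $\alpha$ be the weight of an edge from $p$ to $p'$. Since $\ord h_{p'}\geq d$, we have
$$(\xi h_p+\xi'h_{p'})^{(d)}=\alpha\,h_p^{(d)},$$
and this is regular along $\alpha$ by Lemma \ref{trace}. Thus the coefficients of $\eu_ph_p^{(d)}$ have no poles. They are homogeneous of degree $n+\rho-d$, and they are not all zero.
\end{proof}

\begin{proof}[Proof of Th.~\ref{special}]
Let $p$ be any special point. By the Cauchy--Binet formula
$$h_p=\sum_{\{\beta_1,\dotsc,\beta_\rho\}}\det(D_i\cdot\beta_j)^2\,u_{p,\beta_1}\cdots u_{p,\beta_\rho}\,q^{\beta_1+\cdots+\beta_\rho}.$$
Together with Prop.~\ref{order}, this yields linearly independent classes $\beta_1,\dotsc,\beta_\rho$ with $u_{p,\beta_i}\neq0$ and
\begin{equation}\label{count}
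\sum_i\deg\beta_i=\ord h_p\leq n+\rho.
\end{equation}
They are sums of classes of edges by Lemma \ref{givental}. Those of degree one are classes of lines through $p$, by \eqref{uone}.
\end{proof}

Cor.~\ref{cor} follows at once, since at most $n$ of the $\beta_i$'s have degree greater than one, and all of them have degree at least $\iota$. A vertex lies on exactly $n$ edges, so in particular $\rho\leq2n$.

\section{The case $b_2=2n$}\label{eq}

\noindent The following more precise statement completes the proof of Th.~\ref{main}. As in the Introduction, $S$ is the toric del Pezzo surface of degree $6$.

\begin{thm}\label{main2}
Let $X$ be a positive Hamiltonian GKM manifold of dimension $2n$. Then $b_2(X)=2n$ if and only if $n$ is even and $\Gamma$, with its weights, is the GKM graph of $S^{n/2}$, with $T$ acting through a homomorphism to the torus of $S^{n/2}$.
\end{thm}

The condition is sufficient, since by \eqref{gkm} the graph determines $b_2$. For the converse we first show that every edge is a line. Then we show that at each vertex the edges come in pairs, and that crossing an edge changes only the weights in its own pair. This identifies $\Gamma$ with a product of hexagons.

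\begin{proof}
Assume that $\rho=2n$. We denote by $V_p\subset H_2(X,\Q)$ the span of the classes of the edges at $p$.

\begin{prg}\label{all}
\emph{Every fixed point $p$ is special. The $n$ edges at $p$ are lines with linearly independent classes, and $\eu_ph_p^{(3n)}$ is non-zero and has constant coefficients.}

Suppose first that $p$ is special. At most $n$ of the classes in \eqref{count} have degree one, so the sum of the degrees is at least $3n=n+\rho$. Hence equality holds, and exactly $n$ of them have degree one. With Prop.~\ref{order}, this gives the assertions at $p$.

In particular $h_p^{(3n)}$ has a pole along the weight of every edge from $p$ to a vertex $p'$. Since $h_p+h_{p'}$ has no such pole by Lemma \ref{trace}, we get $h_{p'}^{(3n)}\neq0$. Thus $p'$ is special, and we conclude because $\Gamma$ is connected.
\end{prg}

From now on, given a vertex $p$, we denote by $e_1,\dotsc,e_n$ the edges at $p$. We write $w_i$, $\beta_i$ and $p_i$ for the weight, the class and the other end of $e_i$.

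\begin{prg}\label{congr}
\emph{If $\beta\neq\beta_i$ has degree one, then $u_{p,\beta}$ and $u_{p_i,\beta}$ are regular along $w_i$ and congruent modulo $w_i$.}

Indeed choose $D$ with $D\cdot\beta_i=0$ and $D\cdot\beta=1$, and apply \eqref{gg} to the edge $e_i$. Then $g'^{(0)}=0$, so Cor.~\ref{gradient} gives $u_{p,\beta}=g_\beta+w_ig'_\beta$ and $u_{p_i,\beta}=g_\beta$.
\end{prg}

\begin{prg}\label{stop}
By \eqref{uone}, $u_{p,\beta_j}=\eu_p/(w_j^2\nu_{e_j})$. This function has degree zero and a simple pole along $w_j$. It has no other poles, by \ref{congr} and Lemma \ref{blocks}$(b)$. Hence
$$u_{p,\beta_j}=\gamma_j/w_j,$$
where $\gamma_j$ is a non-zero linear form, not proportional to $w_j$.

We say that \emph{$e_i$ stops $e_j$} if $\gamma_j$ is proportional to $w_i$. At a given vertex, an edge is stopped by at most one edge, and never by itself. If $e_i$ does not stop $e_j$, then $\beta_j$ is the class of an edge at $p_i$. This is clear for $j=i$, and otherwise it follows from \ref{congr} and \eqref{uone}.
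\end{prg}

\begin{prg}\label{span}
\emph{If $e_i$ stops $e_j$, then $\beta_j\notin V_{p_i}$.}

Set $p':=p_i$ and $\alpha:=w_i$. Let $N$ be the number of edges at $p$ stopped by $e_i$, and write $\dim(V_p\cap V_{p'})=n-k$. The classes of the other $n-N$ edges at $p$ lie in $V_p\cap V_{p'}$. So it is enough to show that $k\geq N$, for then they span this intersection.

We compute $h_p$ in a basis of $H^2(X,\Q)$ such that $D_1,\dotsc,D_n$ are dual to $\beta_1,\dotsc,\beta_n$, the remaining $n$ classes vanish on $V_p$, and $n-k$ of these vanish on $V_{p'}$ too. The order one part of the Hessian matrix is diagonal, and is supported in the first $n\times n$ block. Therefore, up to a non-zero constant,
\begin{equation}\label{factor}
h_p^{(3n)}=\det M\cdot\prod_{l=1}^n\frac{\gamma_l}{w_l}\,q^{\beta_l},\qquad M:=\bigl(\partial_a\chi_p(D_b)^{(2)}\bigr)_{a,b>n}.
\end{equation}

If $D$ vanishes on $V_p$, then \eqref{gg} gives
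$$\chi_p(D)^{(2)}=g^{(2)}+\alpha g'^{(2)}+g'^{(1)}\xi^{(1)}.$$
This has at most a simple pole along $\alpha$, because $\alpha\xi^{(1)}=\alpha s^{(1)}-m^{(1)}$. If $D$ also vanishes on $V_{p'}$, then $\alpha g'^{(1)}=\partial_Du_p^{(1)}-\partial_Du_{p'}^{(1)}=0$, and there is no pole. So $\det M$ has a pole of order at most $k$ along $\alpha$.

The product in \eqref{factor} has valuation $N-1$ along $\alpha$, while $h_p^{(3n)}$ has a simple pole by \ref{all}. Thus $-1\geq N-1-k$, as required.
\end{prg}

\begin{prg}\label{square}
\emph{Let $i\neq j$, and suppose that $e_j$ does not stop $e_i$. Then at $p_i$ there is an edge with class $\beta_j$ and weight $w_j$, and $e_i$ does not stop $e_j$.}

Let $Y$ be the sphere $e_j$. Let $Y'$ be the edge at $p_i$ with weight proportional to $w_j$ if there is one, and the point $p_i$ otherwise. These are disjoint invariant submanifolds, and $[Y']|_{p_i}$ is not divisible by $w_j$.

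By Th.~\ref{gw}$(c)$, the polynomial $\langle[Y],[Y']\rangle_{\beta_i}$ is a sum over the edges of class $\beta_i$ joining $Y$ to $Y'$. The edge $e_i$ contributes
$$-\frac{\eu_p}{w_j}\cdot\frac{[Y']|_{p_i}}{w_i^2\nu_{e_i}}=-\frac{\gamma_i\,[Y']|_{p_i}}{w_iw_j},$$
which has a pole along $w_j$. Hence there is a second such edge. No vertex lies on two edges of the same class. So $Y'$ is an edge, from $p_i$ to a vertex $r$ and with weight $cw_j$, and the second edge joins $p_j$ to $r$.

If $D\cdot\beta_i=0$, then $D|_p=D|_{p_i}$ and $D|_{p_j}=D|_r$, so that $D\cdot\beta_j=c\,D\cdot Y'$ by \eqref{abbv}. Therefore the homology class $\beta'$ of $Y'$ satisfies
$$c\beta'-\beta_j\in\Q\beta_i.$$
In particular $\beta'\in V_p$. By \ref{span} and \ref{stop}, applied at $p_i$, it is the class of an edge at $p$. Linear independence now gives $\beta'=\beta_j$ and $c=1$. Finally $\beta_j\in V_{p_i}$, so the last assertion follows from \ref{span}.
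\end{prg}

\begin{prg}\label{pairs}
If no edge stopped $e_i$, then by \ref{square} the weights at $p_i$ would be $-w_i$ and the $w_j$'s for $j\neq i$. This would give $\deg e_i=2$. Hence $e_i$ is stopped by exactly one edge $e_{\tau(i)}$, which we call its \emph{partner}.

By \ref{square}, $\tau$ is an involution without fixed points. \emph{In particular $n$ is even.}

Since $\deg e_i=1$, the weights at $p_i$ are obtained from those at $p$ by the substitution
\begin{equation}\label{hex}
\{w_i,\ w_{\tau(i)}\}\longmapsto\{-w_i,\ w_i+w_{\tau(i)}\}.
\end{equation}
The two edges at $p_i$ with the new weights are partners. Indeed the other edges at $p_i$ have classes in $V_p$, so by \ref{span} they are not stopped by $e_i$.
\end{prg}

\begin{prg}\label{persist}
\emph{For $l\neq i,\tau(i)$, the edges at $p_i$ with weights $w_l$ and $w_{\tau(l)}$ are partners.}

By \eqref{hex} we have $\nu_{e_j}=\prod_{l\neq j,\tau(j)}w_l$, and Th.~\ref{gw}$(c)$ gives
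$$\langle[p]\rangle_{\beta_j}=\frac{\eu_p}{w_j\nu_{e_j}}=w_{\tau(j)}.$$
For a class $\beta$ of degree one, define $\Theta_\beta\in H^2_T(X,\Q)$ by $(\Theta_\beta,a)=\langle a\rangle_\beta$. At a vertex lying on an edge of class $\beta$, the restriction of $\Theta_\beta$ is the weight of the partner of that edge. At all other vertices it is zero.

Fix $l\neq i,\tau(i)$, and set $\Theta:=\Theta_{\beta_{\tau(l)}}$ and $a_l:=\Theta\cdot\beta_i$. Then $\Theta|_p=w_l$ and $\Theta|_{p_i}=w_l-a_lw_i$. So at $p_i$ the partner of the edge with weight $w_{\tau(l)}$ has weight $w_l-a_lw_i$. As $l$ varies these weights are a permutation of the $w_l$'s, by \ref{pairs}. Hence $\sum_la_l=0$.

On the other hand $\Theta|_{p_l}=0$ by \ref{span}. By \ref{square} there is an edge from $p_l$ to a vertex $r$ with class $\beta_i$ and weight $w_i$, so $\Theta|_r=-a_lw_i$. This is either zero or a weight at $r$. Since $-w_i$ is a weight at $r$, the GKM condition gives $a_l\in\{0,1\}$. We conclude that $a_l=0$ for every $l$.
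\end{prg}

\begin{prg}
Call \emph{frame} of a vertex its set of $n/2$ pairs of weights. By \ref{pairs} and \ref{persist}, crossing an edge changes one pair by \eqref{hex} and preserves the others.

Starting from two independent weights, the rule \eqref{hex} produces the six vertices of the hexagon of $S$. Thus the frame of a chosen vertex of $\Gamma$ generates a product of hexagons $\Gamma_0$. This is the graph of $S^{n/2}$, with weights pulled back along a homomorphism from $T$.

Consider the pairs formed by a vertex of $\Gamma$ and a vertex of $\Gamma_0$ with the same frame, joined along edges of equal weight. Let $\widetilde\Gamma$ be the connected component of the initial pair. Both projections $\widetilde\Gamma\to\Gamma$ and $\widetilde\Gamma\to\Gamma_0$ are coverings, hence surjective.

In particular the weights at each vertex of $\Gamma_0$ are pairwise independent, so two different hexagons have no direction in common. It follows that a vertex of $\Gamma_0$ is determined by its frame, and therefore $\widetilde\Gamma\cong\Gamma$.

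We obtain a covering $\Gamma\to\Gamma_0$ which preserves the weights. In each of the two graphs there is exactly one vertex whose weights are all positive on a given generic vector. So the covering has degree one.\qedhere
\end{prg}
\end{proof}

\begin{thebibliography}{GvHS17}

\bibitem[Cas06]{Cas06}
C.~Casagrande, \emph{The number of vertices of a Fano polytope}, Ann.\ Inst.\ Fourier \textbf{56} (2006), 121--130.

\bibitem[Cas24]{Cas24}
C.~Casagrande, \emph{Fano 4-folds with $b_2>12$ are products of surfaces}, Invent.\ Math.\ \textbf{236} (2024), 1--16.

\bibitem[CPS23]{CPS}
A.~Caviedes Castro, M.~Pabiniak, and S.~Sabatini, \emph{Generalizing the Mukai conjecture to the symplectic category and the Kostant game}, Pure Appl.\ Math.\ Q.\ \textbf{19} (2023).

\bibitem[CK23]{CK}
I.~Charton and L.~Kessler, \emph{Monotone symplectic six-manifolds that admit a Hamiltonian GKM action are diffeomorphic to smooth Fano threefolds}, preprint, 2023.

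\bibitem[GH15]{GH}
G.~Gagliardi and J.~Hofscheier, \emph{Gorenstein spherical Fano varieties}, Geom.\ Dedicata \textbf{178} (2015), 111--133.

\bibitem[Giv96]{Giv96}
A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat.\ Math.\ Res.\ Notices (1996), 613--663.

\bibitem[Giv98]{Giv98}
A.~Givental, \emph{Elliptic Gromov--Witten invariants and the generalized mirror conjecture}, Integrable Systems and Algebraic Geometry (Kobe/Kyoto, 1997), World Scientific, 1998, pp.~107--155.

\bibitem[GvHS17]{GHS}
L.~Godinho, F.~von Heymann, and S.~Sabatini, \emph{12, 24 and beyond}, Adv.\ Math.\ \textbf{319} (2017), 472--521.

\bibitem[GKM98]{GKM}
M.~Goresky, R.~Kottwitz, and R.~MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent.\ Math.\ \textbf{131} (1998), 25--83.

\bibitem[HN26]{HN}
Z.~He and B.~Nill, \emph{Gorenstein toric Fano $d$-varieties have Picard ranks at most $2d$}, preprint arXiv:2611.21074, 2026.

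\bibitem[Hir23]{Hir}
A.~Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, preprint, 2023.

\bibitem[Hol26]{Hol}
D.~Holmes, \emph{Hamiltonian GKM spaces via Gromov--Witten theory}, preprint arXiv:2611.14020, 2026.

\bibitem[KMM92]{KMM}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J.~Differential Geom.\ \textbf{36} (1992), 765--779.

\bibitem[LS17]{LS}
C.-C.M.~Liu and A.~Sheshmani, \emph{Equivariant Gromov--Witten invariants of algebraic GKM manifolds}, SIGMA \textbf{13} (2017), paper 048.

\bibitem[\O br07]{Obr}
M.~\O bro, \emph{An algorithm for the classification of smooth Fano polytopes}, preprint arXiv:0704.0049, 2007.

\bibitem[Ope26]{OAI}
OpenAI, \emph{The generalized Mukai conjecture}, preprint, 2026, available at \texttt{github.com/openai/math}.

\bibitem[Ros76]{Ros}
M.~Rosenlicht, \emph{On Liouville's theory of elementary functions}, Pacific J.\ Math.\ \textbf{65} (1976), 485--492.

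\end{thebibliography}

\end{document}
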